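# An O(k + log n)-Approximation Algorithm for Node Weighted Survivable Network Design

Claude

*Autonomous unpublished manuscript*

**Abstract**

In the *node-weighted survivable network design problem* (NW-SNDP) the input is an undirected $n$-node graph with non-negative vertex costs, and a requirement $r(s,t)\le k$ for each pair of vertices. We seek a cheapest set of vertices whose induced subgraph has $r(s,t)$ edge-disjoint $s,t$-paths for every pair. Nutov (SICOMP'10) gave an $O(k\log n)$-approximation, which pays a logarithm for each of the $k$ units of connectivity. We show that the logarithm need only be paid once, and present a deterministic, combinatorial $O(k+\log n)$-approximation algorithm. The ratio matches the integrality gap of the natural cut relaxation up to a constant factor. Unless P = NP, it is optimal up to a constant factor whenever $k=O(\log n)$. The algorithm carries the non-monotone, age-based primal-dual method of Könemann, Sadeghian and Sanità over to higher connectivity.

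## 1 Introduction

An instance of the *node-weighted survivable network design problem* (NW-SNDP) consists of an undirected $n$-node graph, a cost $c(v)\ge 0$ for each vertex, and an integer requirement $r(s,t)\ge 0$ for each unordered pair of vertices. Parallel edges are allowed. A vertex set $U$ is feasible if the subgraph it induces contains $r(s,t)$ edge-disjoint $s,t$-paths for all $s,t$, and we want to minimize $\sum_{v\in U}c(v)$. A *terminal* is a vertex with some positive requirement. We write $h$ for the number of terminals, $k\ge1$ for the largest requirement, and $\Delta$ for the maximum degree.

With costs on edges, the problem has a 2-approximation due to Jain [9], and this yields ratio $2\Delta$ for vertex costs. Vertex costs are harder even for $k=1$. Here Klein and Ravi [10] obtained ratio $O(\log h)$, and a reduction from set cover shows that $o(\log n)$ is impossible unless P = NP [6, 10].

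For general requirements, Nutov [12] gave an $O(k\log h)$-approximation. He also gave a reduction from the densest subgraph problem, which indicates that some dependence on $k$ is unavoidable. Chekuri, Ene and Vakilian [4] obtained ratio $O(k)$ for planar graphs and other minor-closed families. To our knowledge, the product $k\log n$ has remained the best bound for general graphs. Our main result replaces the product by a sum.

**Theorem 1.1.** *There is a deterministic polynomial-time algorithm that computes, for any feasible NW-SNDP instance, a solution of cost at most*
$$\big(178\,k+22\lceil\log_2 q\rceil\big)\cdot lp,$$
*where $q=\min\{h,\Delta+1\}\le n$, and $lp\le opt$ is the optimum value of the relaxation (P) below.*

We have not tried to optimize the constants. Appendix A shows that (P) has gap $\Omega(k+\log h)$, even after adding knapsack-cover inequalities. The worst-case gap is therefore $\Theta(k+\log h)$. By set-cover hardness, the theorem also determines the approximability of NW-SNDP up to a constant factor for all $k=O(\log n)$. For larger $k$ our ratio is $O(k)$, as in planar graphs. In that range we prove tightness only with respect to the LP.

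Section 4 extends the bound to the prize-collecting version, for which $O(k\log n)$ was also the best ratio known [5, 7, 13].

### 1.1 LP Formulation for NW-SNDP

It is convenient to buy sets of edges rather than vertices. Subdivide each edge once, and call the resulting graph $G=(V,E)$. For each original vertex $v$, the edges of $G$ incident to $v$ form a *star* with centre $v$ and cost $c(v)$. A path can traverse an original edge exactly when the stars of both its ends are bought. NW-SNDP is therefore a special case of the following problem.

We are given a family $\Sigma$ of stars that covers $E$, each with at most $\Delta$ edges, and costs $c(\sigma)\ge0$. For $Z\subseteq\Sigma$, let $E(Z)$ be the union of the stars in $Z$. We want a cheapest $Z$ such that $E(Z)$ meets all requirements. We solve the problem in this form, and assume that $E$ itself meets all requirements.

For $X\subseteq V$, let $\delta(X)$ be the set of edges that *cross* $X$, that is, have exactly one end in $X$. Let $\delta_F(X)=\delta(X)\cap F$, and let $r(X)$ be the largest requirement of a pair separated by $X$, or 0 if there is none. An edge set $F$ is *$\ell$-feasible* if
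$$|\delta_F(X)|\ge\min\{r(X),\ell\}\qquad\text{for all }X\subseteq V.$$
By Menger's theorem, the edge sets that meet all requirements are the $k$-feasible ones.

For $D\subseteq\delta(X)$, let $\Gamma(X,D)$ be the set of stars with an edge in $\delta(X)\setminus D$. If $|D|<r(X)$, then every solution contains such a star. This gives the relaxation

$$
\begin{aligned}
\min\quad&\sum_{\sigma\in\Sigma}c(\sigma)x_\sigma&&&&\text{(P)}\\
\text{s.t.}\quad&\sum_{\sigma\in\Gamma(X,D)}x_\sigma\ge1&&\forall X\subseteq V,\ D\subseteq\delta(X),\ |D|<r(X),&&(1)\\
&x\ge0.
\end{aligned}
$$

Our algorithm does not solve (P). We use it only in the analysis.

The *weight* $w(e)$ of an edge is the least cost of a star containing $e$. Any edge set $F$ can be bought for at most $w(F)=\sum_{e\in F}w(e)$. This estimate is poor when many edges of $F$ lie in one star.

### 1.2 Nutov's algorithm

The algorithm of [12] follows the augmentation framework of Williamson, Goemans, Mihail and Vazirani [15]. For each *level* $\ell=1,\dots,k$ in turn, it extends an $(\ell-1)$-feasible solution to an $\ell$-feasible one. Each extension is computed greedily, and costs $O(\log h)\cdot opt$.

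A good approximation for each level separately can really lose the product. Take terminals $t,u_1,\dots,u_m$ of cost 0, with $r(u_i,t)=k$. A *hub* of cost 2 is joined to every terminal by $k$ parallel edges, so $opt\le2$. In addition, each $u_i$ has $k$ private neighbours of cost $1/i$, each also adjacent to $t$.

Suppose that $u_1,\dots,u_i$ still need a path at the current level. The hub then costs $2/i$ per terminal served, while a private neighbour of $u_i$ costs $1/i$. A rule that minimizes this ratio pays $1+\frac12+\dots+\frac1m$ at every level and never buys the hub. Its total cost is $\Omega(k\log m)$. The hub is attractive because it is useful at later levels too, and the rule never looks at them.

### 1.3 The new algorithm

Our starting point is the algorithm of Könemann, Sadeghian and Sanità [11] for node-weighted prize-collecting Steiner tree. Their dual growth is not monotone: it proceeds in phases, and each phase starts from the zero dual. Every growing set has a *core*, and every core has an *age*. A tight constraint at a vertex is not a sufficient reason to connect through it. They require the total age of the cores that load the vertex to exceed the largest of these ages by a margin. A potential function then relates the purchases of different phases.

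We keep this design and add two ingredients.

First, we maintain a *draft* for every level. A draft is a set of edges, not yet bought, that would complete the current purchase up to that level. Drafts let us grow duals for level $\ell$ before level $\ell-1$ has been decided. A phase rebuilds the draft of each level on top of the old draft one level below. We buy only the lowest draft, and only after it has become light.

Second, we apply the age test to the duals of all levels together, discounting each level by a factor of 4 against the one below. A single purchase of stars, of cost $O(lp)$, then halves a potential that accounts for every draft, up to an additive $O(lp)$. After $O(\log q)$ initial phases, three more phases suffice for each level.

For a single level we use the dual growth, reverse deletion and laminar witnesses of [15]. Choosing stars by how much they save on a known solution is in the spirit of Zelikovsky's relative greedy method [16].

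## 2 Algorithm

The algorithm maintains the set $H$ of edges in the stars bought so far, an index $j$, and drafts $S_{j+1},\dots,S_k\subseteq E$. We always set $S_j=\emptyset$. The invariant is

$$H\cup S_\ell\ \text{ is $\ell$-feasible for all } j\le\ell\le k. \tag{I}$$

For $\ell>j$, the *discount* of level $\ell$ is $\lambda_\ell=4^{\,j+1-\ell}$. The discounts sum to at most $4/3$.

We use two procedures, described in Sections 2.1 and 2.2.

- `GrowMoats`$(B,\ell)$ takes an $(\ell-1)$-feasible edge set $B$, called the *base*. It grows a dual solution, and defines from it a non-negative, non-increasing function $g$ on sets of stars.
- `Prune`$(Z)$ refers to such a run and takes a set $Z$ of stars. It returns an edge set $F$ such that $B\cup E(Z)\cup F$ is $\ell$-feasible. We will show that $w(F)\le4g(Z)$.

**Initialization.** Set $H=\emptyset$ and $j=0$. For $\ell=1,\dots,k$, run `GrowMoats`$(S_{\ell-1},\ell)$, and let $S_\ell$ be the union of $S_{\ell-1}$ and `Prune`$(\emptyset)$.

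**A phase.** Discard all earlier duals. For every $\ell>j$, run `GrowMoats`$(H\cup S_{\ell-1},\ell)$, and call the resulting function $g_\ell$. Define
$$\Phi(Z)=\sum_{\ell>j}\lambda_\ell\,g_\ell(Z),\qquad \operatorname{gain}_Z(\sigma)=\Phi(Z)-\Phi(Z\cup\{\sigma\}).$$
Start with $Z=\emptyset$. As long as $\Phi(Z)>\Phi(\emptyset)/8$ and some star of positive cost satisfies
$$\operatorname{gain}_Z(\sigma)\ge c(\sigma),\tag{$\star$}$$
add to $Z$ such a star with the largest ratio $\operatorname{gain}_Z(\sigma)/c(\sigma)$.

When this loop stops, let $F_\ell$ be the output of `Prune`$(Z)$ for the run of level $\ell$. Buy the stars in $Z$. Finally, update all drafts simultaneously, using the old drafts on the right-hand side:
$$S_\ell\leftarrow S_{\ell-1}\cup F_\ell\qquad(j<\ell\le k).$$

**A commit.** For each edge of $S_{j+1}$, buy a cheapest star containing it. Then empty $S_{j+1}$ and increase $j$ by one.

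After the initialization, the algorithm runs $\lceil\log_2q\rceil$ phases. It then performs $k$ commits, with three phases between any two consecutive commits. It outputs all the stars bought.

### 2.1 GrowMoats

Fix $\ell$ and an $(\ell-1)$-feasible base $B$. For an edge set $A\supseteq B$, call $X\subseteq V$ *violated for $A$* if $r(X)\ge\ell$ and $|\delta_A(X)|<\ell$. For such a set,

$$|\delta_B(X)|=\ell-1,\quad\text{and no edge of }A\setminus B\text{ crosses }X. \tag{2}$$

The set $A$ is $\ell$-feasible exactly when no set is violated for it. A *moat* of $A$ is an inclusion-wise minimal violated set. Violated sets form an uncrossable family, and we use two standard consequences of this.

**Fact 2.1** ([15]). *Let $A$ be $(\ell-1)$-feasible.*

*(a) If $X$ is a moat of $A$ and $W$ is violated for $A$, then $X\subseteq W$ or $X\cap W=\emptyset$. In particular, the moats are pairwise disjoint.*

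*(b) Let $F\subseteq E\setminus A$ be inclusion-wise minimal such that $A\cup F$ is $\ell$-feasible. Then there is a laminar family $\{W_e:e\in F\}$ of sets violated for $A$, with $\delta_F(W_e)=\{e\}$ for each $e\in F$.*

The procedure runs over time $\tau\ge0$, starting with $y_X=0$ for all $X$. The *load* of an edge $e\notin B$ is the sum of $y_X$ over the sets $X$ that it crosses. The edge is *tight* if its load equals $w(e)$. Let $A_\tau$ consist of $B$ and all edges that are tight at time $\tau$.

At time $\tau$ we raise $y_X$ at unit rate for every moat $X$ of $A_\tau$. We stop when no moat is left. By (2), a tight edge receives no further load, so loads never exceed weights. For every moat $X$ that occurs, we *record* the constraint (1) of the pair $(X,\delta_B(X))$. By (2), this is a constraint of (P).

**Cores and ages.** Each moat at time 0 is a *core*, and is its own core. When edges become tight, each moat of the enlarged edge set was already violated before, and so contains an old moat. It inherits the core of one such old moat, chosen arbitrarily. Cores that are not inherited *die*, and $\operatorname{age}(C)$ is the time at which $C$ dies.

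For $\tau<\operatorname{age}(C)$, let $M_C(\tau)$ be the moat with core $C$. The set $M_C(\tau)$ only grows with $\tau$. Since living cores and moats are in bijection,
$$\sum_X y_X=\sum_C\operatorname{age}(C). \tag{3}$$

**The function $g$.** Once the run is complete, call a core $C$ *young* at time $\tau$ if $\tau<\operatorname{age}(C)/2$. A star $\sigma$ *touches* $C$ at time $\tau$ if $C$ is young at that time and some edge of $\sigma\setminus B$ crosses $M_C(\tau)$.

Given $Z\subseteq\Sigma$, join two young cores if some star of $Z$ touches both at time $\tau$. The connected components of the resulting graph on the young cores are the *$Z$-groups* at time $\tau$. Let $n_Z(\tau)$ be their number, and put
$$g(Z)=\int_0^\infty n_Z(\tau)\,d\tau .$$

Thus $g(\emptyset)$ is half the total age of the cores. To see the link with [11], suppose that $\sigma$ touches certain cores throughout their youth, and touches no others. Then $g(\emptyset)-g(\{\sigma\})$ is half their total age, leaving out the oldest. Condition $(\star)$ asks that this surplus, discounted and summed over the levels, pay for the star.

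### 2.2 Prune

Given a run of `GrowMoats` and a set $Z$ of stars, let $F$ initially consist of the edges outside $B\cup E(Z)$ that are tight at the end of the run. Examine these edges in the reverse of the order in which they became tight, breaking ties arbitrarily. Delete an edge from $F$ whenever $B\cup E(Z)\cup F$ stays $\ell$-feasible without it. Return the remaining set $F$.

## 3 Analysis

### 3.1 Correctness

Every moat is crossed by an edge outside $B$, because $E$ is $k$-feasible. Hence `GrowMoats` ends after at most $|E|$ changes of $A_\tau$, and its final edge set is $\ell$-feasible. It follows that `Prune` returns a set $F$ with $B\cup E(Z)\cup F$ $\ell$-feasible.

The initialization therefore establishes (I). In a phase, (I) shows that each base $H\cup S_{\ell-1}$ is $(\ell-1)$-feasible. The new set $H\cup S_\ell$ equals this base together with $E(Z)\cup F_\ell$, so (I) is preserved. A commit also preserves (I). At the end $j=k$, so the output is feasible.

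The moats of $A$ can be found by maximum flow computations. For each ordered pair $(s,t)$ with $r(s,t)\ge\ell$ and only $\ell-1$ edge-disjoint paths in $A$, compute the minimal source side of a minimum $s,t$-cut. The moats are the minimal sets among these.

An edge is loaded at rate 0, 1 or 2, so all event times have polynomial encoding length. The function $n_Z$ is a step function with polynomially many steps, so $g(Z)$ is easy to evaluate. A phase selects each star at most once, and $k\le|E|$. The algorithm thus runs in polynomial time and records polynomially many constraints.

For the rest of Section 3, fix any $x\ge0$ that satisfies all constraints recorded by the algorithm, and let
$$L=\sum_\sigma c(\sigma)x_\sigma .$$
For example, $x$ may be an optimum solution of (P).

### 3.2 Bounding the weight at one level

We consider a single run of `GrowMoats`$(B,\ell)$. Our first lemma is weak duality.

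**Lemma 3.1.** *If $B\cup S$ is $\ell$-feasible, then $g(\emptyset)\le w(S)/2$.*

*Proof.* By (2), every set $X$ with $y_X>0$ is crossed by an edge of $S\setminus B$. So $\sum_Xy_X$ is at most the total load of these edges, which is at most $w(S)$. Now apply (3). $\square$

The duals were grown without knowledge of $Z$. Even so, once $Z$ is free, we need to pay only once for each group of moats.

**Lemma 3.2.** *For every $Z\subseteq\Sigma$, the output $F$ of* `Prune`$(Z)$ *satisfies $w(F)\le4g(Z)$.*

*Proof.* All edges of $F$ are tight, and therefore
$$w(F)=\int_0^\infty\sum_{X\text{ moat of }A_\tau}|\delta_F(X)|\,d\tau .$$
We show that the integrand is at most $2n_Z(\tau/2)$. Integrating this bound gives the lemma.

Fix $\tau$, and let $A=A_\tau\cup E(Z)$ and $F'=F\setminus A_\tau$. By (2), only edges of $F'$ contribute to the integrand, so we may assume $F'\neq\emptyset$.

The set $A\cup F'$ is $\ell$-feasible. When `Prune` examined an edge $e\in F'$, all edges of $A\cup F'$ were still present, and $e$ could not be deleted. So $F'$ is minimal in the sense of Fact 2.1(b). Let $\{W_e:e\in F'\}$ be the laminar family given there.

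Each $W_e$ is violated for $A$, and hence also for $A_\tau$. It therefore contains a moat of $A_\tau$, and by Fact 2.1(a) it splits no moat of $A_\tau$.

The cores alive at time $\tau$ are exactly those that are young at time $\tau/2$. Suppose that $\sigma\in Z$ touches $C$ and $C'$ at time $\tau/2$. Then $M_C(\tau)$ and $M_{C'}(\tau)$ each contain an end of an edge of $\sigma\setminus B$. These edges lie in $A\setminus B$, so none of them crosses $W_e$. All their ends are thus on the same side of $W_e$ as the centre of $\sigma$, and so are both moats. Consequently, for each $Z$-group at time $\tau/2$, the time-$\tau$ moats of its cores all lie on one side of $W_e$.

Arrange the sets $W_e$ and the set $V$ in a tree by inclusion, with root $V$. The *home* of a vertex is the smallest of these sets that contains it. By the previous paragraph, all vertices in the time-$\tau$ moats of one group have the same home. Mark these homes. Then the number $a$ of marked tree nodes is at most $n_Z(\tau/2)$. Every non-root leaf is marked, since it contains a moat.

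An edge $e\in F'$ crosses $W_e$ and no other set of the family. The homes of its ends are therefore $W_e$ and the parent of $W_e$. As the moats are disjoint, the integrand is at most the sum of the tree degrees of the marked nodes.

Let $b$ be the number of unmarked nodes. Each of them has degree at least 2, except that the root may have degree 1. So the degrees of the marked nodes sum to at most $2(a+b-1)-(2b-1)<2a$. $\square$

The next lemma is the reason for considering only young cores. A core that touches a star late enough lives long enough to absorb it.

**Lemma 3.3.** *The set of times at which a star $\sigma$ touches at least one core has measure at most $4c(\sigma)$.*

*Proof.* Write $\gamma=c(\sigma)$. Every edge of $\sigma$ has weight at most $\gamma$. If $\gamma=0$, then $\sigma\subseteq A_0$, and by (2) the star never touches a core. Assume $\gamma>0$.

Suppose that $e\in\sigma\setminus B$ has an end in $M_C(\tau)$, and that $\tau+\gamma<\operatorname{age}(C)$. We claim that both ends of $e$ lie in $M_C(\tau+\gamma)$. Otherwise $e$ crosses the moat of $C$ throughout $[\tau,\tau+\gamma]$. It is then tight at time $\tau+\gamma$ while still crossing a moat, contrary to (2).

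Now let $\tau_0$ be the first time in $[2\gamma,\infty)$ at which $\sigma$ touches a core. If there is no such time, we are done. Otherwise call the core $C$. Since $C$ is young,
$$\operatorname{age}(C)>2\tau_0\ge\tau_0+2\gamma .$$
By the claim, the centre of $\sigma$ lies in $M_C(\tau_0+\gamma)$. Applying the claim again, every edge of $\sigma\setminus B$ has both ends in $M=M_C(\tau_0+2\gamma)$.

Any moat at time $\tau_0+2\gamma$ or later is violated for $A_{\tau_0+2\gamma}$. By Fact 2.1(a), it contains $M$ or is disjoint from $M$, so no edge of $\sigma\setminus B$ crosses it. All touching times therefore lie in $[0,2\gamma)\cup[\tau_0,\tau_0+2\gamma)$. $\square$

We can now compare $g$ with the fractional solution.

**Lemma 3.4.** *We have $g(\emptyset)\le4qL$. Moreover, for every $Z\subseteq\Sigma$,*
$$\sum_\sigma x_\sigma\big(g(Z)-g(Z\cup\{\sigma\})\big)\ \ge\ g(Z)-4L .$$

*Proof.* Let $d_\sigma(\tau)$ be the number of $Z$-groups at time $\tau$ that contain a core touched by $\sigma$ at that time.

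Consider a young core $C$ with moat $X=M_C(\tau)$. The stars touching $C$ are exactly those of $\Gamma(X,\delta_B(X))$. This constraint was recorded, so their $x$-values sum to at least 1. Taking one core from each group gives
$$\sum_\sigma x_\sigma d_\sigma(\tau)\ge n_Z(\tau). \tag{4}$$

Moats are disjoint and each contains a terminal. A moat crossed by an edge of $\sigma$ also contains one of the at most $\Delta+1$ vertices of $\sigma$. Hence $d_\sigma(\tau)\le q$, and Lemma 3.3 gives $\int d_\sigma(\tau)\,d\tau\le4q\,c(\sigma)$. Integrating (4) for $Z=\emptyset$ proves the first statement.

Adding $\sigma$ to $Z$ merges the $d_\sigma(\tau)$ groups that it touches, so
$$n_Z(\tau)-n_{Z\cup\{\sigma\}}(\tau)=d_\sigma(\tau)-\mathbf 1[d_\sigma(\tau)\ge1].$$
Multiply by $x_\sigma$, sum over $\sigma$, and integrate. By (4), the terms $d_\sigma(\tau)$ contribute at least $g(Z)$. By Lemma 3.3, the indicators contribute at most $4L$. $\square$

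### 3.3 Approximation Factor Guarantee

We first bound the cost of a phase, and then measure its progress with the potential function
$$\Psi=\sum_{\ell>j}\lambda_\ell\,w(S_\ell).$$

**Lemma 3.5.** *The set $Z$ bought in a phase costs at most $22L$, and satisfies $\Phi(Z)\le\max\{\Phi(\emptyset)/8,\ 7L\}$.*

*Proof.* Consider the set $Z$ at any point of the loop. Let $\rho$ be the largest ratio $\operatorname{gain}_Z(\sigma)/c(\sigma)$ over the stars of positive cost, or 0 if there are none. Stars of cost 0 never touch a core and have no gain. Hence $\sum_\sigma x_\sigma\operatorname{gain}_Z(\sigma)\le\rho L$.

Sum the inequality of Lemma 3.4 over the levels, with multipliers $\lambda_\ell$. Since $\sum_\ell\lambda_\ell\le4/3$, we obtain
$$\Phi(Z)\le\Big(\rho+\frac{16}{3}\Big)L\le7\max\{\rho,1\}\,L. \tag{5}$$

If the loop stops because no star satisfies $(\star)$, then $\rho<1$, and so $\Phi(Z)\le7L$. Otherwise it stops with $\Phi(Z)\le\Phi(\emptyset)/8$. This proves the second statement.

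Whenever a star $\sigma$ is added, we have $\rho\ge1$, and (5) yields
$$c(\sigma)=\frac{\operatorname{gain}_Z(\sigma)}{\rho}\le7L\cdot\frac{\operatorname{gain}_Z(\sigma)}{\Phi(Z)} .$$
Suppose that $m\ge1$ stars are added, and let $\Phi_0>\dots>\Phi_m$ be the successive values of $\Phi(Z)$. Then $\Phi_{m-1}>\Phi_0/8$, and the total cost is at most
$$7L\sum_{i=1}^m\frac{\Phi_{i-1}-\Phi_i}{\Phi_{i-1}}\le7L\Big(1+\ln\frac{\Phi_0}{\Phi_{m-1}}\Big)\le7(1+\ln8)L\le22L.\qquad\square$$

The next lemma shows that this one purchase serves all levels. Each old draft is used twice: it bounds the dual of its own level, and it becomes part of the new draft one level up. The discounts make the second use cheap.

**Lemma 3.6.** *A phase changes the potential from $\Psi$ to a value $\Psi'\le\Psi/2+28L$.*

*Proof.* Let $S_\ell$ denote the drafts at the start of the phase. The base of level $\ell$ contains $H$, so by (I) its union with $S_\ell$ is $\ell$-feasible. Lemma 3.1 gives $g_\ell(\emptyset)\le w(S_\ell)/2$, and hence $\Phi(\emptyset)\le\Psi/2$.

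By Lemma 3.2, the new draft of level $\ell$ has weight at most $w(S_{\ell-1})+4g_\ell(Z)$. Recall that $S_j=\emptyset$, and that $\lambda_\ell=\lambda_{\ell-1}/4$ for $\ell\ge j+2$. Therefore
$$\Psi'\le\sum_{\ell>j}\lambda_\ell\,w(S_{\ell-1})+4\Phi(Z)\le\frac\Psi4+4\Phi(Z).$$
By Lemma 3.5, $4\Phi(Z)\le\Psi/4+28L$. $\square$

**Theorem 3.7.** *Let $\alpha=178k+22\lceil\log_2q\rceil$. If $x\ge0$ satisfies all recorded constraints, then the stars bought by the algorithm cost at most $\alpha\sum_\sigma c(\sigma)x_\sigma$.*

*Proof.* By Lemmas 3.2 and 3.4, each step of the initialization adds weight at most $16qL$. So initially $w(S_\ell)\le16q\ell L$, and
$$\Psi\le16qL\sum_{\ell\ge1}\ell\,4^{1-\ell}=\frac{256}{9}\,qL\le29qL .$$
By Lemma 3.6, any $p$ consecutive phases take the potential from $\Psi$ to at most $2^{-p}\Psi+56L$.

We claim that $\Psi\le112L$ just before every commit. Before the first commit, the $\lceil\log_2q\rceil$ initial phases have reduced $\Psi$ to at most $29L+56L$. A commit removes one term of $\Psi$ and multiplies the remaining discounts by 4, so it leaves $\Psi\le448L$. The next three phases reduce this to at most $448L/8+56L=112L$. The claim follows by induction.

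Since $\lambda_{j+1}=1$, a commit costs at most $w(S_{j+1})\le\Psi\le112L$. There are $k$ commits and at most $3k+\lceil\log_2q\rceil$ phases. By Lemma 3.5, the total cost is at most
$$112kL+22\big(3k+\lceil\log_2q\rceil\big)L=\alpha L.\qquad\square$$

Taking $x$ to be an optimum solution of (P) proves Theorem 1.1.

## 4 Prize-Collecting Algorithm

In *prize-collecting* NW-SNDP we are given demands $(s_i,t_i,r_i)$ with penalties $\pi_i\ge0$, and $k=\max_i r_i$. A solution pays for its vertices. It also pays $\pi_i$ for every demand for which it has fewer than $r_i$ edge-disjoint $s_i,t_i$-paths.

We use threshold rounding, as in Bienstock et al. [1]. To avoid separating over all constraints (1), we use the rounding algorithm itself as the separation routine, following Carr et al. [2].

**Theorem 4.1.** *Prize-collecting NW-SNDP has a deterministic polynomial-time $2\alpha$-approximation algorithm, where $\alpha=O(k+\log q)$ is as in Theorem 3.7.*

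*Proof.* Scale the costs and penalties to integers. Demands that the whole graph cannot satisfy are paid for by every solution, so we may remove them.

For an integer $T\ge0$, let $Q_T$ be the polytope of vectors $(x,z)$ with entries in $[0,1]$ that satisfy
$$\sum_\sigma c(\sigma)x_\sigma+\sum_i\pi_iz_i\le T$$
and
$$\sum_{\sigma\in\Gamma(X,D)}x_\sigma+z_i\ge1 \tag{6}$$
for every demand $i$, every $X$ separating $s_i$ from $t_i$, and every $D\subseteq\delta(X)$ with $|D|<r_i$. If $T\ge opt$, then $Q_T\neq\emptyset$.

Apply the ellipsoid method [8] to $Q_T$. Given a query point $(x,z)$, first check the bounds on the variables and the objective constraint. If these hold, run the algorithm of Section 2 on the demands with $z_i\le1/2$. Then check whether $2x$ satisfies the polynomially many recorded constraints.

Suppose that it violates the constraint of $(X,D)$. The set $X$ separates some retained demand $i$ with $r_i>|D|$. For this demand, the left-hand side of (6) is less than $\frac12+\frac12$, and we have found a separating inequality.

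Otherwise, Theorem 3.7 bounds the cost of the computed solution by $2\alpha\sum_\sigma c(\sigma)x_\sigma$. Its penalties are at most $2\sum_i\pi_iz_i$. We stop with a solution of value at most $2\alpha T$.

So in polynomial time we either find a solution of value at most $2\alpha T$, or certify that $Q_T=\emptyset$ and hence $opt>T$. Binary search over $0\le T\le\sum_i\pi_i$ finds a successful $T$ such that $T=0$ or the run for $T-1$ fails. Since $opt$ is an integer, $T\le opt$. $\square$

## A Examples for the Integrality Gap

For a pair $(X,D)$ as in (1), put $R=r(X)-|D|$. Every integral solution satisfies the knapsack-cover inequality [2]
$$\sum_\sigma\min\big\{|\sigma\cap(\delta(X)\setminus D)|,\ R\big\}\,x_\sigma\ge R. \tag{7}$$
Dividing by $R$ shows that (7) implies (1). The two examples below are adapted from [10] and [3], respectively.

**Proposition A.1.** *Over NW-SNDP instances with requirements at most $k$ and at most $h$ terminals, the worst-case integrality gap of (P) is $\Theta(k+\log h)$. The same holds with (1) replaced by (7).*

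*Proof.* The upper bound is Theorem 1.1. For the lower bound it suffices to give one family with gap $\Omega(\log h)$ and one with gap $\Omega(k)$, both for (7). In both, we set $x_\sigma=1$ for all stars of cost 0.

*Gap $\Omega(\log h)$.* Take a set-cover instance with at most $h-1$ elements and integrality gap $\Omega(\log h)$ [14]. Create a vertex for each set, with the cost of that set, and join it to its elements and to a root. The elements and the root have cost 0, and each element requires one path to the root. Every integral solution contains a set cover.

Give the stars of the set vertices the values of an optimum fractional cover. If $X$ separates an element from the root, then it cuts the path between them through each set containing that element. So either a star of cost 0 crosses $X$, or the stars of all these sets do. In both cases (7) holds, as $D=\emptyset$ and $R=1$.

*Gap $\Omega(k)$.* Let $k\ge2$ and $r(s,t)=k$. For $i=1,\dots,k$, add a *branch* with vertices $u_i$ and $v_i$. It has two parallel edges $su_i$, $k$ parallel edges $u_iv_i$, and $k$ parallel edges $v_it$. Each $v_i$ has cost 1, and all other vertices have cost 0. A branch carries at most two paths, so $opt\ge k/2$. Give the star of each $v_i$ the value $2/k$, for a total cost of 2.

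Consider (7) for a set $X$ separating $s$ from $t$. It holds if some star of cost 0 has at least $R$ edges in $\delta(X)\setminus D$. Otherwise, every edge of $\delta(X)\setminus D$ in a star of cost 0 contributes 1 to the left-hand side.

Call branch $i$ *wide* if $X$ separates $v_i$ from $u_i$ or from $t$. A wide branch has at least $k-|D|=R$ edges in $\delta(X)\setminus D$, and so contributes at least $2R/k$. If at least $k/2$ branches are wide, (7) follows. If not, $X$ separates $s$ from more than $k/2$ of the vertices $u_i$. Then more than $k-|D|=R$ edges of $\delta(X)\setminus D$ lie in stars of cost 0, and (7) follows again. $\square$

## B Algorithm Pseudocode

**Algorithm 1** `SurvivableNetwork`$(G,\Sigma,c,r)$

```
H ← ∅;  j ← 0;  S_0 ← ∅
for ℓ = 1, …, k:
    run GrowMoats(S_{ℓ-1}, ℓ)
    S_ℓ ← S_{ℓ-1} ∪ Prune(∅)
call Phase ⌈log₂ q⌉ times
while j < k:
    for each e ∈ S_{j+1}:
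        buy a cheapest star containing e and add its edges to H
    S_{j+1} ← ∅;  j ← j + 1
    if j < k: call Phase three times
return all stars bought
```

**Algorithm 2** `Phase`

```
for ℓ = j+1, …, k:
    g_ℓ ← GrowMoats(H ∪ S_{ℓ-1}, ℓ)
Φ ← Σ_{ℓ>j} 4^{j+1-ℓ} g_ℓ;  Z ← ∅
while Φ(Z) > Φ(∅)/8 and some star of positive cost satisfies (⋆):
    add to Z such a star σ maximizing gain_Z(σ)/c(σ)
for ℓ = k down to j+1:
    S_ℓ ← S_{ℓ-1} ∪ Prune(Z), using the run of level ℓ
buy Z;  H ← H ∪ E(Z)
```
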